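\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Fbar}{\bar{\mathbb{F}}_p}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\half}{\tfrac{1}{2}}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\title[Endomorphism algebras in characteristic $p$]{Endomorphism algebras of abelian varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

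\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p$ which is not algebraic over $\FF_p$. We take up a question of Mumford and Oort: which division algebras are endomorphism algebras of abelian varieties of a given dimension over $k$? We answer it for all primes, all dimensions, and all four Albert types. Outside the classical case of complex multiplication, the answer consists of conditions on local invariants and a short list of exceptions. We also determine which Newton polygons can accompany a given algebra.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be a simple abelian variety of dimension $g$ over an algebraically closed field $k$. Its endomorphism algebra
$$ D = \End^0(A) = \End(A) \otimes \QQ $$
is an \emph{Albert algebra}: a finite dimensional division algebra over $\QQ$ which admits a positive involution. Let $K$ be the center of $D$, and write
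$$ e = [K:\QQ], \qquad d^2 = [D:K], \qquad n = \frac{2g}{de}. $$
There are four types of Albert algebras. In the first three $K$ is totally real, and $D$ is equal to $K$ (type I), a totally indefinite quaternion algebra (type II), or a totally definite quaternion algebra (type III). In type IV the center is a CM field. The number $n$ is always an integer, and $n = 1$ exactly when $A$ has complex multiplication.

In characteristic $0$, the pairs $(D,g)$ which occur were determined by Albert and Shimura \cite{Albert}, \cite{Shimura}. Over $\Fbar$ one always has $n = 1$, and the pairs are given by Honda--Tate theory \cite{TateHT}. Neither theory covers the other fields of characteristic $p$. There is no rational homology for $D$ to act on, so $d$ need not divide $n$, and $A$ need not lift to characteristic $0$ together with its endomorphisms. Mumford lists the numerical restrictions which survive, and asks to what extent they are complete \cite[\S 21]{Mumford}. Oort studied the problem in \cite{OortEnd}, and it appears among the open questions of \cite{OortFF}:
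\begin{quote}
Given $p$ and $g$, which Albert algebras are endomorphism algebras of $g$-dimensional abelian varieties in characteristic $p$?
\end{quote}

To state the answer we need some terminology. For a place $v \mid p$ of $K$, let $f_v = [K_v:\QQ_p]$ be the local degree. A \emph{slope function} on $K$ assigns to each $v \mid p$ a number $\lambda_v \in \QQ \cap [0,1]$, with $\lambda_v + \lambda_{\bar v} = 1$. It is \emph{primitive} if it is not pulled back from a proper subfield of $K$. We say that $D$ is \emph{rigid at $p$} if $p$ splits completely in $K$ and $\Inv_v D \ne 0$ for every $v \mid p$. Finally, $\QQ_{p,\infty}$ is the quaternion algebra over $\QQ$ ramified at $p$ and $\infty$.

\begin{thm}\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p$ which is not algebraic over $\FF_p$. Let $D$ be an Albert algebra, let $g \ge 1$, and put $n = 2g/de$. There is an abelian variety of dimension $g$ over $k$ with endomorphism algebra $D$ if and only if $n$ is an integer and the following holds, according to the type of $D$.
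\begin{enumerate}
\item[(I)] $n$ is even.
\item[(II)] $n$ is even, and $n \ge 4$ if $D$ is rigid at $p$.
\item[(III)] Either $n$ is even and $n \ge 4$, or $n$ is odd and $D \cong \QQ_{p,\infty} \otimes K$. In the second case we also require that $K = \QQ$ if $n = 1$, and that $p$ does not split completely in $K$ if $n = 3$.
\item[(IV)] $n \Inv_v D = 0$ for all $v \nmid p$. If $n = 1$, we also require a primitive slope function with $\lambda_v f_v \equiv \Inv_v D$ for all $v \mid p$. If $n = 2$, we exclude the following cases:
\begin{enumerate}
\item[(a)] $v = \bar v$ for every $v \mid p$;
\item[(b)] $D$ is rigid at $p$;
\item[(c)] $e = 2$;
\item[(d)] $e = 4$, the places above $p$ form a single pair $v \ne \bar v$, and $\Inv_v D = \half$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{rmk}
The case $n = 1$ is Honda--Tate theory, and is included for completeness. For $n \ge 2$, the closest earlier results are the following. Gerritzen \cite{Gerritzen} and Oort--van der Put \cite{OvdP} used rigid analytic uniformization to realize every Albert algebra in some dimension, necessarily a multiple of $[D:\QQ]$. Oort treated abelian surfaces and varieties of prime dimension \cite{OortEnd}. Recently Tafazolian answered a weaker question of Oort, by showing that every positive rational number is a ratio $2g/[D:\QQ]$ \cite{Tafazolian}, and Papikian solved the analogous classification problem for Drinfeld modules \cite{Papikian}.
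\end{rmk}

We deduce Theorem~\ref{thm:main} from a finer statement, which also prescribes the $p$-divisible group. If $D$ acts on $A$, there is an isogeny
$$ A[p^\infty] \sim \prod_{v \mid p} \prod_\lambda X_{v,\lambda}, $$
where $X_{v,\lambda}$ is isoclinic of slope $\lambda$ and $D$ acts on it through $D_v$. Write the height of $X_{v,\lambda}$ as $d f_v m_v(\lambda)$. We call the collection $m = (m_v)$ the \emph{type} of $A$.

\begin{defn}\label{defn:type}
A \emph{Newton type of rank $n$} for $D$ is a collection of functions $m_v : \QQ \cap [0,1] \to \ZZ_{\ge 0}$, for $v \mid p$, such that:
\begin{enumerate}
\item[(N1)] $\sum_\lambda m_v(\lambda) = n$ and $m_{\bar v}(\lambda) = m_v(1-\lambda)$;
\item[(N2)] $m_v(\lambda)(\lambda f_v - \Inv_v D) = 0$ in $\QQ/\ZZ$;
\item[(N3)] $n \Inv_v D = 0$ for finite $v \nmid p$, and $n(\half - \Inv_v D) = 0$ for real $v$.
\end{enumerate}
It is \emph{basic} if each $m_v$ is supported on one slope $\lambda_v$. In that case $(\lambda_v)$ is a slope function on $K$.
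\end{defn}

\begin{thm}\label{thm:main2}
Let $k$ and $D$ be as in Theorem~\ref{thm:main}. There is an abelian variety over $k$ with endomorphism algebra $D$ and type $m$ if and only if $m$ is a Newton type, of rank $n$ say, and one of the following holds:
\begin{enumerate}
\item $n = 1$, and the slope function of $m$ is primitive;
\item $n = 2$, $m$ is not basic, and either $D$ has type I or II, or $D$ has type IV and $m_v \ne m_{\bar v}$ for some $v$;
\item $n \ge 3$, and $m$ is not basic.
\end{enumerate}
\end{thm}

Our starting point is the method by which Behrens and Hopkins realize finite subgroups of the Morava stabilizer group at mod $p$ points of unitary Shimura stacks \cite{BH}. They embed the group in a global division algebra whose invariants are dictated by slopes, by computing the Brauer class of the centralizer of a large CM field. They then arrange for a positive involution to preserve the embedding. We apply this to $D$ in place of a finite group, and obtain a polarized abelian variety over $\Fbar$ with an action of $D$ of any Newton type. For $D = \QQ$, the use of a CM field with prescribed completions goes back to Lenstra and Oort \cite{LO}. Tafazolian also starts from a Honda--Tate variety.

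The variety so obtained has too many endomorphisms. We remove them with one explicit deformation over $\Fbar[[t]]$, which multiplies the Frobenius of the Dieudonn\'e module by a unipotent element, in the manner of \cite[\S 7]{Faltings}. We show that a surviving endomorphism commutes with the unipotent radical of the parabolic subgroup defined by the slopes. (This radical plays a similar role in the local monodromy computations of \cite{DvH}.) Semisimplicity then supplies the opposite radical. No integral model of a Shimura variety is used, so $p$ may equal $2$, and may ramify in $K$ or in $D$.

\subsection*{Organization of the paper}$\quad$

In Section~\ref{sec:overview}, we recall the theorems of Honda, Tate, Zarhin and Mori, and show that the choice of $k$ does not matter.

In Section~\ref{sec:types}, we show that conditions (N1)--(N3) are necessary.

In Section~\ref{sec:negative}, we find extra endomorphisms in the excluded cases. This proves one direction of Theorem~\ref{thm:main2}.

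In Section~\ref{sec:global}, we realize every Newton type by an action of $D$ on an abelian variety over a finite field.

In Section~\ref{sec:involutions}, we choose a polarization of this variety.

In Section~\ref{sec:deform}, we construct the deformation.

In Section~\ref{sec:positive}, we compute its endomorphism algebra, and finish the proofs of Theorems~\ref{thm:main2} and \ref{thm:main}.

In Section~\ref{sec:rmks}, we extend the classification to varieties which are not simple, and record some other consequences.

\subsection*{Conventions}$\quad$

\begin{itemize}
\item An \emph{action} of a $\QQ$-algebra on $A$ is a unital homomorphism to $\End^0(A)$.
\item A bar denotes complex conjugation on a CM field, and the identity on a totally real field. The fixed field in $K$ is $K^+$.
\item In type IV we have $\Inv_v D + \Inv_{\bar v} D = 0$, and $\Inv_v D = 0$ if $v = \bar v$ \cite[\S 21]{Mumford}.
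\item The slope of an isoclinic $p$-divisible group is its dimension divided by its height. We often write $m_v$ as a list of $n$ slopes.
\item The \emph{degree} of a central simple algebra is the square root of its dimension.
\item $\ell$ is a prime different from $p$, and $V_\ell A$ is the rational Tate module.
\end{itemize}

\section{Overview of endomorphism algebras}\label{sec:overview}

We begin with three known results. For the first two, see \cite{Tate}, \cite{TateHT} and \cite[Ch.~1]{CCO}.

\begin{lem}\label{lem:free}
Suppose that a number field $L$ acts on $A$, and let $r = 2\dim A/[L:\QQ]$. Then $V_\ell A$ is free of rank $r$ over $L \otimes \QQ_\ell$, and for $w \mid p$ the isogeny factor $A[w^\infty]$ of $A[p^\infty]$ has height $r[L_w:\QQ_p]$. If $A$ is defined over $\FF_q$ and $L$ contains its Frobenius $\pi$, then $A[w^\infty]$ is isoclinic of slope $w(\pi)/w(q)$.
\end{lem}

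\begin{thm}[Honda, Tate]\label{thm:HT}
Every Weil $q$-number is the Frobenius of a simple abelian variety over $\FF_q$. If the Frobenius $\pi$ of $B/\FF_q$ generates a field, then $\End^0_{\FF_q}(B)$ is central simple over $\QQ(\pi)$, of degree $2\dim B/[\QQ(\pi):\QQ]$. Its invariant at $w \mid p$ is
$$ \frac{w(\pi)}{w(q)}\,[\QQ(\pi)_w:\QQ_p], $$
and it is split at all other finite places.
\end{thm}

\begin{thm}[Tate, Zarhin, Mori; see \cite{Zarhin}]\label{thm:Zarhin}
Let $A$ be an abelian variety over a finitely generated field $\kappa$ of characteristic $p$. Then $\End_\kappa(A) \otimes \QQ_\ell$ is the commutant in $\End(V_\ell A)$ of the absolute Galois group of $\kappa$.
\end{thm}

Weil numbers are produced from slope functions by the following standard lemma.

\begin{lem}\label{lem:Weil}
Let $\lambda$ be a slope function on a CM or totally real field $L$. For some power $q$ of $p$ there is a Weil $q$-number $\pi \in L$ with $w(\pi)/w(q) = \lambda_w$ for all $w \mid p$. In any number field, two Weil $q$-numbers with the same valuations above $p$ differ by a root of unity.
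\end{lem}

\begin{proof}
For sufficiently divisible $c$, the ideal $\prod \mf{p}_w^{c\lambda_w w(p)}$ has a generator $\alpha$. Then $\alpha\bar\alpha = p^c\eta$ for a unit $\eta = \bar\eta$, and we take $\pi = \alpha^2/\eta$ and $q = p^{2c}$. For the second statement, the quotient has absolute value $1$ at every place.
\end{proof}

Suppose that a number field $K$ acts on an abelian variety $A$ over an algebraically closed field of characteristic $p$. After an isogeny, the ring of integers of $K$ acts by endomorphisms. We can then spread $A$ out, with all of its endomorphisms, to an abelian scheme over a smooth connected variety $S$ over a finite field. After shrinking $S$, the Newton polygons of the groups $A[v^\infty]$ are constant on $S$ \cite[Thm.~2.3.1]{KatzSlope}. We call such an abelian scheme a \emph{model} of $A$. Its \emph{monodromy group} $G$ is the image of $\pi_1(S)$ in $GL(V_\ell A)$. By Theorem~\ref{thm:Zarhin},
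\begin{equation}\label{eq:commutant}
\End^0(A) \otimes \QQ_\ell = \End_{G'}(V_\ell A) \qquad \text{for every open subgroup } G' \subseteq G.
\end{equation}

The next lemma is Serre's specialization argument \cite[\S 10.6]{Serre}.

\begin{lem}\label{lem:specialize}
Let $A$ and $K$ be as above, and let $k$ be as in Theorem~\ref{thm:main}. There is an abelian variety $A'/k$ of the same dimension, and an isomorphism $\End^0(A) \cong \End^0(A')$, such that $A[v^\infty]$ and $A'[v^\infty]$ have the same Newton polygon for each $v \mid p$.
\end{lem}

\begin{proof}
Choose a model, and let $r = \dim S$. If $r = 0$ we may base change from $\Fbar$. Otherwise, shrink $S$ so that it is finite \'etale over an open subset of affine $r$-space over $\FF_p$. Pass to the generic fiber of the first coordinate $t$. Now $S$ is finite \'etale over an open subset $U$ of affine $(r-1)$-space over the Hilbertian field $\FF_p(t)$.

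The Frattini subgroup of the compact $\ell$-adic Lie group $G$ is open, so it defines a connected finite \'etale cover $S' \to S$. Choose a rational point of $U$ whose fiber in $S'$ is connected. Its fiber in $S$ is a point $s$, whose Galois group surjects onto the Frattini quotient of $G$, and hence onto $G$. By Theorem~\ref{thm:Zarhin}, specialization at $s$ is an isomorphism on geometric endomorphism algebras. The residue field of $s$ is finite over $\FF_p(t)$, so it embeds in $k$.
\end{proof}

\section{Newton types}\label{sec:types}

We shall use the same linear algebra for Tate modules and for Dieudonn\'e modules. Let $*$ be a positive involution of $D$, and let $\Omega$ be an algebraically closed field of characteristic $0$. Let $V$ be a $D \otimes \Omega$-module which is free of rank $dn$ over $K \otimes \Omega$. Suppose that $V$ has a non-degenerate alternating form whose adjoint involution restricts to $*$. Since $D \otimes \Omega$ is a product of copies of $M_d(\Omega)$, we have
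\begin{equation}\label{eq:Morita}
V = \bigoplus_{\tau : K \to \Omega} \Omega^d \otimes W_\tau, \qquad \dim W_\tau = n.
\end{equation}
Let $\mf{g}$ be the Lie algebra of skew-adjoint $D$-linear endomorphisms of $V$.

\begin{lem}\label{lem:Morita}
In types I and II, each $W_\tau$ is a symplectic space and $\mf{g} = \prod_\tau \mf{sp}(W_\tau)$. In type III, each $W_\tau$ is a quadratic space and $\mf{g} = \prod_\tau \mf{so}(W_\tau)$. In type IV, the spaces $W_\tau$ and $W_{\bar\tau}$ are in duality, and $\mf{g}$ has one factor $\mf{gl}(W_\tau)$ for each pair $\{\tau,\bar\tau\}$.
\end{lem}

\begin{proof}
The form pairs the summands indexed by $\tau$ and $\bar\tau$, which proves the statement in type IV. In the other types, $*$ induces on each $M_d(\Omega)$ the adjoint involution of a bilinear form on $\Omega^d$. This form is symmetric in types I and II and alternating in type III, as one sees at a real place. The form on $\Omega^d \otimes W_\tau$ is its tensor product with a form on $W_\tau$ of the opposite symmetry.
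\end{proof}

We write $\mf{g}_\tau$ for the factor of $\mf{g}$ which acts on $W_\tau$.

\begin{prop}\label{prop:necessary}
If $\End^0(A) = D$, then the type of $A$ is a Newton type of rank $n = 2\dim A/de$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:free} gives $\sum_\lambda m_v(\lambda) = n$. The Rosati involution of a polarization restricts to conjugation on $K$, so $A[\bar v^\infty]$ is isogenous to the dual of $A[v^\infty]$. This gives (N1).

If $X_{v,\lambda} \ne 0$, then $\End^0(X_{v,\lambda})$ is central simple over $\QQ_p$, of degree $df_vm_v(\lambda)$ and invariant $\lambda$. The centralizer of $K_v$ in it has degree $dm_v(\lambda)$ and invariant $\lambda f_v$ over $K_v$. Hence the centralizer of $D_v$ has degree $m_v(\lambda)$ and invariant $\lambda f_v - \Inv_v D$. Thus $m_v(\lambda)$ is an integer, and (N2) holds.

For a finite place $v \nmid p$, the $v$-adic Tate module has dimension $dn$ over $K_v$. The centralizer of $D_v$ in its endomorphism ring has degree $n$ and invariant $-\Inv_v D$. Finally, the condition at real places says that $n$ is even in types I and II, which follows from Lemma~\ref{lem:Morita}.
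\end{proof}

\section{Negative results}\label{sec:negative}

In this section $A$ is an abelian variety with $\End^0(A) = D$, of type $m$ and rank $n$. We choose a model over $S/\FF_q$, with monodromy group $G$. A point $s \in S(\FF_{q^r})$ has a Frobenius endomorphism $\pi_s \in \End^0(A_s)$. Its action on the Tate module defines a conjugacy class in $G$, and by the Chebotarev theorem the union of these classes is dense. The algebra $K[\pi_s]$ is a product of fields $L_j$ of degree at most $2\dim A$. Lemma~\ref{lem:free} applies to the corresponding isogeny factors of $A_s$.

The first result is a form of the familiar rigidity of basic points (compare \cite[Ch.~6]{RZ}).

\begin{prop}\label{prop:basic}
If $m$ is basic, then $n = 1$ and the slope function of $m$ is primitive.
\end{prop}

\begin{proof}
Suppose that the slope function is pulled back from a subfield $K' \subseteq K$, possibly $K$ itself. After enlarging $q$, Lemma~\ref{lem:Weil} gives a Weil $q$-number $\pi_0 \in K'$ with these slopes. For $s \in S(\FF_{q^r})$, the elements $\pi_s$ and $\pi_0^r$ have the same valuations above $p$ in each $L_j$. They therefore differ by a root of unity, whose order is bounded in terms of $\dim A$. So there is a $c \ge 1$ with $\pi_s^c = \pi_0^{rc}$ for all $s$.

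By density, $\gamma^c \in K' \otimes \QQ_\ell$ for all $\gamma \in G$. The set of $c$th powers in an $\ell$-adic Lie group contains an open subgroup. By (\ref{eq:commutant}), $D \otimes \QQ_\ell$ contains every $K'$-linear endomorphism of $V_\ell A$. Comparing dimensions, we get
$$ \frac{(den)^2}{[K':\QQ]} \le d^2e. $$
This forces $n = 1$ and $K' = K$.
\end{proof}

\begin{prop}\label{prop:ranktwo}
Suppose that $n = 2$. Then $D$ does not have type III. If $D$ has type IV, then $m_v \ne m_{\bar v}$ for some $v$.
\end{prop}

\begin{proof}
Decompose $V_\ell A \otimes \bar\QQ_\ell$ as in (\ref{eq:Morita}). Then $G$ acts on each plane $W_\tau$. By (\ref{eq:commutant}), these representations are indecomposable and pairwise non-isomorphic on every open subgroup.

In type III, $G$ acts on $W_\tau$ by orthogonal similitudes. A subgroup of index at most $2$ preserves both isotropic lines, which is a contradiction.

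Suppose that $D$ has type IV and that $m_v = m_{\bar v}$ for all $v$. Then the two slopes of each $m_v$ add up to $1$. The $K$-linear determinant of $\pi_s$ on the Tate module is
$$ \delta_s = \prod_j N_{L_j/K}(\pi_s)^{r_j} \in K, $$
where $r_j$ is the rank of the $j$th factor over $L_j \otimes \QQ_\ell$. For $s \in S(\FF_{q^r})$, all complex absolute values of $\delta_s$ equal $q^{rd}$, and Lemma~\ref{lem:free} gives
$$ \frac{v(\delta_s)}{v(q^r)} = d\sum_\lambda \lambda\, m_v(\lambda) = d \qquad (v \mid p). $$
Hence $\delta_s/q^{rd}$ is a root of unity in $K$. Let $\nu$ be the cyclotomic character, which is the similitude character of $G$. By density, the character $\nu^{-1}\det W_\tau$ has finite order. On its kernel we have
$$ W_{\bar\tau} \cong W_\tau^\vee \otimes \nu \cong W_\tau^\vee \otimes \det W_\tau \cong W_\tau, $$
which is again a contradiction.
\end{proof}

A Newton type of rank $1$ is basic. Therefore Propositions~\ref{prop:necessary}, \ref{prop:basic} and \ref{prop:ranktwo} show that the conditions of Theorem~\ref{thm:main2} are necessary.

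\section{Constructions over finite fields}\label{sec:global}

We turn to existence. Fix an Albert algebra $D$ and a Newton type $m$ of rank $n$. Following \cite{BH}, we look for a CM field $L$ over which the invariants of $D$ agree with the invariants dictated by the slopes.

We use a standard consequence of weak approximation and Krasner's lemma. Given a number field, and \'etale algebras of a common degree over finitely many of its completions, there is a field extension of that degree with those completions. Archimedean places are allowed.

\begin{lem}\label{lem:L}
Suppose that $K$ is a CM field or that $n$ is even. There is a CM field $L$ of degree $n$ over $K$, and a slope function $\lambda$ on $L$, such that:
\begin{enumerate}
\item $m_v(\mu)$ is the sum of the degrees $[L_w:K_v]$ over the $w \mid v$ with $\lambda_w = \mu$;
\item $D \otimes_K L$ has invariant $\lambda_w[L_w:\QQ_p]$ at each $w \mid p$, and is split at all other places.
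\end{enumerate}
\end{lem}

\begin{proof}
For each $v \mid p$ and each slope $\mu$ of $m_v$, choose a field extension $P_{v,\mu}$ of $K_v$ of degree $m_v(\mu)$. Factors of degree $0$ are to be omitted below.

Suppose that $K$ is totally real. Then $m_v(\half)$ is even. Choose a totally real extension $L^+/K$ of degree $n/2$, and then a totally imaginary quadratic extension $L/L^+$, so that for $v \mid p$
$$ L^+_v = P' \times \prod_{\mu < 1/2} P_{v,\mu}, \qquad L_v = P'' \times \prod_{\mu < 1/2} (P_{v,\mu} \times P_{v,\mu}). $$
Here $P'$ is a field of degree $m_v(\half)/2$ over $K_v$, and $P''$ is a quadratic field extension of $P'$. Give $P''$ the slope $\half$, and give the two copies of $P_{v,\mu}$ the slopes $\mu$ and $1-\mu$. At the finite places $v \nmid p$ where $D$ ramifies, require $L_v$ to be a field. Then (1) is clear, and (2) follows from (N2) and (N3).

Suppose that $K$ is a CM field. We take $L = L^+ \otimes_{K^+} K$, where $L^+/K^+$ is totally real of degree $n$, with the following completions at places $u$ of $K^+$.
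\begin{itemize}
\item If $u \mid p$ splits as $v\bar v$, take $L^+_u = \prod_\mu P_{v,\mu}$. The factor $P_{v,\mu}$ gives one place of $L$ over $v$ and one over $\bar v$. Give them the slopes $\mu$ and $1-\mu$.
\item If $u \mid p$ lies under a single place $v$, take
$$ L^+_u = (K^+_u)^{m_v(1/2)} \times \prod_{\mu < 1/2} P_{v,\mu}. $$
Since $P_{v,\mu}$ contains $K_v$, it gives two conjugate places of $L$, each of degree $m_v(\mu)$ over $v$. Give them the slopes $\mu$ and $1-\mu$. Give the remaining places the slope $\half$.
\item If $u \nmid p$ and $D$ ramifies above $u$, take $L^+_u$ to be a field. Such a $u$ splits in $K$, so the places of $L$ above it have degree $n$ over $K$.
\end{itemize}
Again (1) is clear. At the places of slope $\half$ in the second item, (2) holds because $\Inv_v D = 0$ and $f_v$ is even. Elsewhere it follows from (N2) and (N3).
\end{proof}

\begin{prop}\label{prop:seed}
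There is an abelian variety $A_0/\Fbar$ with an action of $D$ of type $m$. If $(L,\lambda)$ is as in Lemma~\ref{lem:L}, we may assume that the action extends to $D \otimes_K L$, and that $L$ contains the Frobenius of $A_0$ relative to some finite field.
\end{prop}

\begin{proof}
Suppose first that Lemma~\ref{lem:L} applies. Choose a Weil $q$-number $\pi \in L$ with slope function $\lambda$. Let $B/\FF_q$ be simple with Frobenius $\pi$, and let $\Delta = \End^0_{\FF_q}(B)$, a division algebra of degree $\delta$ over $\QQ(\pi)$. By Theorem~\ref{thm:HT} and Lemma~\ref{lem:L}(2), the algebras $\Delta \otimes_{\QQ(\pi)} L$ and $D \otimes_K L$ have the same local invariants. Therefore
$$ (D \otimes_K L) \otimes_{\QQ(\pi)} \Delta^{op} \cong M_{d\delta}(L). $$
The simple module of this algebra is a right $\Delta$-vector space of dimension $r = d[L:\QQ(\pi)]/\delta$. We obtain a $\QQ(\pi)$-linear embedding
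$$ D \otimes_K L \hookrightarrow M_r(\Delta) = \End^0_{\FF_q}(B^r). $$
Let $A_0$ be the base change of $B^r$. Then $2\dim A_0 = d[L:\QQ]$. By Lemma~\ref{lem:free}, the group $A_0[w^\infty]$ has height $d[L_w:\QQ_p]$ and slope $\lambda_w$. So $A_0$ has type $m$, by Lemma~\ref{lem:L}(1).

Suppose now that $K$ is totally real and $n$ is odd. By (N3), $D$ has type III and is split at the finite places not dividing $p$. By (N1), each $m_v(\half)$ is odd, so (N2) gives $\Inv_v D \equiv f_v/2$. Thus
\begin{equation}\label{eq:odd}
D \cong \QQ_{p,\infty} \otimes K.
\end{equation}
If $C$ is a supersingular elliptic curve, then $D$ acts on $C^e$, with rank $1$ and slope $\half$. Removing one slope $\half$ from each $m_v$ leaves a Newton type of even rank $n-1$. We take the product of $C^e$ with a variety of that type, or $C^e$ itself if $n = 1$.
\end{proof}

\section{Involutions}\label{sec:involutions}

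To algebraize deformations of $A_0$, we need a polarization compatible with $D$. As in \cite{BH}, we use the following lemma.

\begin{lem}[{\cite[Lem.~9.2]{Kottwitz}}]\label{lem:polarization}
If a semisimple $\QQ$-algebra with a positive involution $*$ acts on an abelian variety, then there is a polarization whose Rosati involution restricts to $*$.
\end{lem}

\begin{proof}
Take any polarization $\psi$, and an orthogonal basis $b_1 = 1, b_2, \ldots$ for the positive form $\Tr(xy^*)$. Put $\psi' = \sum_i \Tr(b_ib_i^*)^{-1}\, b_i^\vee \psi b_i$. Right multiplications by $b$ and $b^*$ are adjoint for this form, so $\psi' b = (b^*)^\vee \psi'$. A positive multiple of $\psi'$ is a polarization.
\end{proof}

One case needs more care, because $\mf{so}_4$ is not simple. As in characteristic $0$ \cite{Shimura}, the issue is a discriminant.

\begin{prop}\label{prop:polarized}
Fix a positive involution $*$ of $D$. There is a polarized abelian variety $A_0/\Fbar$, with an action of $D$ of type $m$, whose Rosati involution $\dag$ restricts to $*$. If $D$ has type III and $n = 4$, we may also arrange that
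\begin{equation}\label{eq:noskew}
\text{no } x \in \End^0(A_0) \text{ commuting with } D \text{ has } x^\dag = -x \text{ and } x^2 \in K^\times.
\end{equation}
\end{prop}

\begin{proof}
The first statement follows from Proposition~\ref{prop:seed} and Lemma~\ref{lem:polarization}.

For the second, choose a finite place $y \nmid p$ of $K$ where $D$ splits, and a non-square $c \in K_y^\times$. In the proof of Lemma~\ref{lem:L}, impose the extra conditions
$$ L^+_y = K_y \times K_y, \qquad L_y = (K_y \times K_y) \times K_y(\sqrt{c}). $$
Write $L = L^+(z)$ with $\bar z = -z$. Then $N_{L/K}(z) = N_{L^+/K}(z^2)$ is not a square in $K_y$. Apply Lemma~\ref{lem:polarization} to $D \otimes_K L$, with the tensor product of $*$ and conjugation. Thus $z^\dag = -z$.

As in Lemma~\ref{lem:Morita}, the $y$-adic Tate module is $K_y^2 \otimes W$, where $W$ is a $4$-dimensional quadratic space over $K_y$. Let $Q$ be its Gram matrix. If $x$ is an invertible skew-adjoint operator on $W$, then $Qx$ is alternating, so $\det Q \cdot \det x$ is a square. By Lemma~\ref{lem:free}, $W$ is free of rank $1$ over $L_y$. Taking $x = z$, we see that $\det Q$ is not a square. An element $x$ as in (\ref{eq:noskew}) would act on $W$ with trace $0$ and scalar square, and hence with determinant $(x^2)^2$. This is impossible.
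\end{proof}

\section{Explicit deformations}\label{sec:deform}

Let $A_0/\Fbar$ be a polarized abelian variety with an action of $D$, such that the Rosati involution preserves $D$. Let $\WW$ be the ring of Witt vectors of $\Fbar$, with Frobenius $\sigma$. Let $(\Lambda, F)$ be the contravariant Dieudonn\'e module of $A_0$, and put $M = \Lambda[1/p]$. Endomorphisms of $A_0$ act on $M$ from the right. The distinction between an algebra and its opposite plays no role below, and we suppress it.

The polarization gives a non-degenerate alternating form on $M$, with $\langle Fx,Fy\rangle = p\langle x,y\rangle^\sigma$. Let $M = \bigoplus M^\lambda$ be the slope decomposition, and let $h$ be the operator which acts on $M^\lambda$ as the scalar $\lambda$. We grade the algebra $\End(M)$ of $\WW[1/p]$-linear maps by the eigenvalues of $\ad h$. The operator
$$ \varphi(x) = FxF^{-1} $$
preserves this grading, and is isoclinic of slope $a$ in degree $a$. In particular, if $x \ne 0$ is homogeneous of negative degree, then the sequence $\varphi^i(x)$, $i \ge 0$, is unbounded.

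Let $\mf{g} \subseteq \End(M)$ be the Lie algebra of skew-adjoint $D$-linear maps. It is stable under $\varphi$. It contains $h - \half$, because the form pairs $M^\lambda$ with $M^{1-\lambda}$. So $\mf{g}$ is graded, and we put
$$ \mf{u} = \bigoplus_{a<0} \mf{g}^a. $$

\begin{prop}\label{prop:deform}
There is an abelian scheme over $\Fbar[[t]]$ lifting $A_0$, together with its polarization and its action of $D$, whose geometric generic fiber $A$ has the following properties:
\begin{enumerate}
\item $A$ has the same type as $A_0$;
\item specialization embeds $\End^0(A)$ in the centralizer of $\mf{u}$ in $\End^0(A_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
The algebra $\End^0(A_0)$ is countable. A finite dimensional vector space over the uncountable field $\WW[1/p]$ is not a countable union of proper subspaces. So we may choose $N \in \mf{u}$ such that every element of $\End^0(A_0)$ which commutes with $N$ commutes with $\mf{u}$. The element $N$ is nilpotent. After multiplying it by a power of $p$, we have $N^j/j! \in p\End(\Lambda)$ for all $j \ge 1$.

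Extend $\sigma$ and $\varphi$ to power series by $t \mapsto t^p$. Define
$$ \td\Lambda = \Lambda[[t]], \qquad u = \exp(tN), \qquad \td F = u \circ (F \otimes \sigma). $$
Since $u$ is an automorphism of $\td\Lambda$, the cokernel of the linearization of $\td F$ is killed by $p$. The product
$$ \Phi = u\,\varphi(u)\,\varphi^2(u)\cdots \in \End(M)[[t]] $$
converges $t$-adically, and satisfies $\td F\Phi = \Phi(F \otimes \sigma)$. Let $\nabla$ be the connection on $M[[t]]$ whose horizontal sections are $\Phi(M)$. Then $\td F$ is horizontal. We have $\nabla = \mathrm{d} - \omega\,\mathrm{d}t$ with $\omega = \Phi'\Phi^{-1}$, and differentiating $\Phi = u\varphi(\Phi)$ gives
$$ \omega = N + t^{p-1}\,u \cdot p\varphi(\omega) \cdot u^{-1}. $$
The operator $p\varphi$ preserves $\End(\Lambda)$. Iterating this equation therefore shows that $\omega \in p\End(\Lambda)[[t]]$. So $\nabla$ preserves $\td\Lambda$ and is trivial modulo $p$. In particular, it is topologically quasi-nilpotent.

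Thus $(\td\Lambda, \td F, \nabla)$ is a Dieudonn\'e crystal over $\Fbar[[t]]$. By de Jong's theorem \cite[Main Thm.~1]{deJong}, the Dieudonn\'e functor is an anti-equivalence from $p$-divisible groups over $\Fbar[[t]]$ to such crystals. We obtain a deformation of $A_0[p^\infty]$. Both $u$ and $\Phi$ commute with $D$ and preserve the form, so the order $D \cap \End(A_0)$ and the quasi-polarization lift. The Serre--Tate theorem \cite[Thm.~1.2.1]{KatzST} gives a polarized formal abelian scheme with an action of this order. It is algebraizable, by Grothendieck's existence theorem.

The filtration of $\td\Lambda[1/p]$ induced by the subspaces $\bigoplus_{\mu \le \lambda} M^\mu$ is stable under $D$ and $\td F$, and $u$ acts trivially on its graded pieces. This proves (1).

The Galois group of $\Fbar((t))$ acts trivially on $V_\ell A$, because $\Fbar[[t]]$ is strictly henselian. So every endomorphism of $A$ is defined over $\Fbar((t))$, and extends to the abelian scheme. Specialization is injective. Let $f \in \End^0(A_0)$ be in its image. The lift of $f$ acts horizontally on $\td\Lambda[1/p]$, and hence acts as $\Phi f\Phi^{-1}$. We conclude that the power series $\Phi f\Phi^{-1}$ has bounded coefficients.

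Suppose that $[N,f] \ne 0$. Write $N = \sum_{b<0} N_b$ with $N_b \in \mf{g}^b$, and let $a$ be the largest degree with $[N_a,f] \ne 0$. The element $f$ has degree $0$ and is fixed by $\varphi$. The coefficients of $\Phi f\Phi^{-1} - f$ are linear combinations of the brackets
$$ \ad(\varphi^{i_1}N_{b_1}) \cdots \ad(\varphi^{i_r}N_{b_r})\,f, \qquad r \ge 1. $$
Such a bracket has degree $b_1 + \cdots + b_r$, and vanishes unless $b_r \le a$. So it can contribute in degree $a$ only if $r = 1$ and $b_1 = a$. The degree $a$ component of $\Phi f\Phi^{-1}$ is therefore
$$ \sum_{i \ge 0} \varphi^i([N_a,f])\,t^{p^i}. $$
Its coefficients are unbounded, since $a < 0$. This contradiction shows that $f$ commutes with $N$, and hence with $\mf{u}$.
\end{proof}

\section{Positive results}\label{sec:positive}

The main work of this section is the following theorem.

\begin{thm}\label{thm:positive}
Suppose that $m$ satisfies condition (2) or (3) of Theorem~\ref{thm:main2}. Let $A_0$ be as in Proposition~\ref{prop:polarized}, and let $A$ be as in Proposition~\ref{prop:deform}. Then $\End^0(A) = D$.
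\end{thm}

Put $E = \End^0(A)$, so that $D \subseteq E \subseteq \End^0(A_0)$. The algebra $E$ is semisimple. It is stable under $\dag$, because the polarization lifts. Let $\Omega$ be an algebraic closure of $\WW[1/p]$, and denote extension of scalars to $\Omega$ by a subscript. The algebra $E_\Omega = E \otimes_\QQ \Omega$ acts faithfully on $M_\Omega$. Indeed, $E \otimes \QQ_p$ injects into the $\varphi$-invariants of $\End(M)$, and $\QQ_p$-independent invariants are independent over $\WW[1/p]$.

We decompose $M_\Omega$ as in (\ref{eq:Morita}). An embedding $\tau : K \to \Omega$ determines a place $v \mid p$. The isocrystal of $X_{v,\lambda}$ is free over $K_v \otimes \WW[1/p]$, since $\sigma$ permutes the factors of this ring transitively. Hence $h$ acts on $W_\tau$ with the eigenvalue $\lambda$ occurring $m_v(\lambda)$ times.

\begin{lem}\label{lem:ideal}
For some $\tau$, the algebra $E$ commutes with a simple ideal $\mf{s}$ of the factor $\mf{g}_\tau$ of $\mf{g}_\Omega$.
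\end{lem}

\begin{proof}
The commutant of $E$ in $\End(M_\Omega)$ is a semisimple algebra, so the trace form of $M_\Omega$ is non-degenerate on it. It is stable under the adjoint involution, whose two eigenspaces are orthogonal for the trace form. Hence the trace form is non-degenerate on its skew-adjoint part, which is the centralizer $\mf{c}$ of $E$ in $\mf{g}_\Omega$.

Since $h - \half$ lies in $\mf{c}$, the Lie algebra $\mf{c}$ is graded. The trace form pairs degree $a$ with degree $-a$, so $\dim\mf{c}^a = \dim\mf{c}^{-a}$. The same argument, with $D$ in place of $E$, applies to $\mf{g}_\Omega$. By Proposition~\ref{prop:deform}, we have $\mf{c}^a = \mf{g}^a_\Omega$ for $a < 0$. So this equality holds for all $a \ne 0$.

The subspaces $\mf{g}^a_\Omega$ with $a \ne 0$ generate an ideal, since they are normalized by $\mf{g}^0_\Omega$. Thus $\mf{c}$ contains every simple ideal on which $\ad h$ is non-zero. As $m$ is not basic, there is a $\tau$ for which $h$ is not a scalar on $W_\tau$. By Lemma~\ref{lem:Morita} and our hypothesis, $\mf{g}_\tau$ is $\mf{sp}_n$, $\mf{gl}_n$, or $\mf{so}_n$ with $n \ge 3$. In each case its center consists of scalars, so $\ad h$ is non-zero on some simple ideal of $\mf{g}_\tau$.
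\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
Fix $\tau$ and $\mf{s}$ as in Lemma~\ref{lem:ideal}. Let $Z$ be the centralizer of $D$ in $E$. It is a $\dag$-stable $K$-algebra, and the centralizer of $K$ in $E$ is $D \otimes_K Z$. It suffices to show that $Z = K$, and that $K$ is central in $E$.

By faithfulness, there is an embedding
$$ Z \otimes_{K,\tau} \Omega \hookrightarrow \End_{\mf{s}}(W_\tau). $$
Unless $\mf{g}_\tau = \mf{so}_4$, the ideal $\mf{s}$ is the derived algebra of $\mf{g}_\tau$. It then acts irreducibly on $W_\tau$, and $Z = K$. If $\mf{g}_\tau = \mf{so}_4$, then $W_\tau$ is the tensor product of two symplectic planes $P$ and $P'$, with $\mf{s} = \mf{sl}(P)$. The self-adjoint elements of $\End_{\mf{s}}(W_\tau) = \End(P')$ are the scalars, so the self-adjoint elements of $Z$ lie in $K$. If $Z \ne K$, there is therefore a non-zero $x \in Z$ with $x^\dag = -x$. Its square is self-adjoint, and is non-zero because $\dag$ is positive. This contradicts (\ref{eq:noskew}). So $Z = K$ in all cases.

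For an embedding $\rho : K \to \Omega$, let $\epsilon_\rho \in K \otimes \Omega$ be the corresponding idempotent. We have shown that $\epsilon_\rho E_\Omega \epsilon_\rho \cong M_d(\Omega)$ for all $\rho$. To see that $K$ is central, we must show that $\epsilon_{\rho'}E_\Omega\epsilon_\rho = 0$ for $\rho' \ne \rho$. The group $\Aut(\Omega)$ acts on $E_\Omega$ and permutes the $\epsilon_\rho$ transitively, so we may take $\rho = \tau$.

As an $\mf{s}$-module, $W_\tau$ is a sum of non-trivial irreducibles, while $W_{\rho'}$ is trivial for $\rho' \notin \{\tau,\bar\tau\}$. Hence $\epsilon_{\rho'}E_\Omega\epsilon_\tau = 0$ for such $\rho'$. This finishes types I, II and III. In type IV with $n \ge 3$, the standard representation of $\mf{sl}_n$ is not self-dual, so $\epsilon_{\bar\tau}E_\Omega\epsilon_\tau$ vanishes as well.

Finally, suppose that $D$ has type IV, that $n = 2$, and that $\epsilon_{\bar\tau}E_\Omega\epsilon_\tau \ne 0$. Applying $\Aut(\Omega)$, we get $\epsilon_{\bar\rho}E_\Omega\epsilon_\rho \ne 0$ for every $\rho$. Now $E_\Omega$ is a product of matrix algebras. Since $\epsilon_\rho E_\Omega\epsilon_\rho \cong M_d(\Omega)$, each $\epsilon_\rho$ is an idempotent of rank $d$ in a single factor. So $\epsilon_\rho$ and $\epsilon_{\bar\rho}$ lie in the same factor, and are conjugate by a unit of $E_\Omega$. This unit commutes with $h$. Hence $h$ has the same eigenvalues, with multiplicity, on $W_\rho$ and $W_{\bar\rho}$. That is, $m_v = m_{\bar v}$ for every $v$, contrary to our hypothesis.
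\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Necessity was proved in Section~\ref{sec:negative}. In cases (2) and (3), existence follows from Theorem~\ref{thm:positive}, Proposition~\ref{prop:deform}(1) and Lemma~\ref{lem:specialize}.

Consider case (1). If $K$ is totally real, the slope function is constant, so $K = \QQ$. Then $D = \QQ_{p,\infty}$ by (\ref{eq:odd}), and we take a supersingular elliptic curve. If $K$ is a CM field, take $A_0$ as in Proposition~\ref{prop:seed}, with Frobenius $\pi \in L = K$. For every $j \ge 1$ the slope function is pulled back from $\QQ(\pi^j)$, so $\QQ(\pi^j) = K$. By Theorem~\ref{thm:HT}, $\End^0(A_0)$ has degree $d$ over $K$, and hence equals $D$. Base change from $\Fbar$ to $k$ does not change it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We must decide when $D$ has a Newton type of rank $n$ as in Theorem~\ref{thm:main2}. Condition (N3) does not involve the slopes. Conditions (N1) and (N2) can be checked separately above each place of $K^+$ dividing $p$.

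\emph{Type I.} By (N3), $n$ is even. The list $(0,\ldots,0,1,\ldots,1)$ is then allowed at every $v$, and is not basic.

\emph{Types II and III, with $n$ even.} Here (N3) is automatic, and it rules out odd $n$ in type II. For $n \ge 4$, use $(0,0,\half,\ldots,\half,1,1)$ at every $v$. For $n = 2$, type III is excluded. In type II, the list $(\half,\half)$ is always allowed. A list $(\lambda,1-\lambda)$ with $0 \le \lambda < \half$ is allowed exactly when $\lambda f_v \equiv \Inv_v D$. Such a $\lambda$ exists unless $f_v = 1$ and $\Inv_v D = \half$. So there is a non-basic type exactly when $D$ is not rigid at $p$.

\emph{Type III, with $n$ odd.} By (\ref{eq:odd}), we need $D \cong \QQ_{p,\infty} \otimes K$. The slope $\half$ is then allowed with any multiplicity. For $n \ge 5$, use $(0,0,\half,\ldots,\half,1,1)$. For $n = 3$, a non-constant list has the form $(\half - j/f_v, \half, \half + j/f_v)$ with $j$ a positive integer, and one exists exactly when $f_v \ge 2$. For $n = 1$, the constant slope function is primitive exactly when $K = \QQ$.

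\emph{Type IV.} Condition (N3) is the stated condition on invariants, and the case $n = 1$ is immediate. Let $n \ge 2$. At a place $v = \bar v$, the list $(0,\half,\ldots,\half,1)$ is allowed. At a pair $v \ne \bar v$, the function $m_v$ determines $m_{\bar v}$. Label the pair so that $\Inv_v D$ is represented by $a \in [0,\half]$, and write $f = f_v$. For $n \ge 3$, take the slope $a/f$ with multiplicity $n-2$ and the slope $(a+\half)/f$ with multiplicity $2$. These choices give a non-basic type.

Now let $n = 2$. We need a place where the list is non-constant, and a place where it is \emph{unbalanced}, meaning that its sum is not $1$. A place of $K^+$ which does not split in $K$ admits a non-constant list, but no unbalanced list. A split place always admits an unbalanced list: take $(0,0)$ if $a = \half$, and $(a/f,a/f)$ otherwise. Its non-constant lists are the pairs of distinct elements of $[0,1]$ of the form $(a+j)/f$, $j \in \ZZ$. These exist unless $f = 1$ and $a \ne 0$. This shows that cases (a) and (b) must be excluded.

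Assume that neither (a) nor (b) holds. Then some place of $K^+$ above $p$ admits a non-constant list, some place admits an unbalanced list, and every place admits one or the other. If there are at least two places, we can therefore meet the two requirements at different places. If there is only one, it is split, $f = e/2$, and a single list must meet both requirements. The list $(a/f,(a+1)/f)$ does so unless $2a+1 = f$, that is, unless $(f,a)$ is $(1,0)$ or $(2,\half)$. In these two cases it is the only non-constant list. They give the remaining instances of (c), and case (d).
\end{proof}

\section{Concluding remarks}\label{sec:rmks}

We close with some consequences. Throughout, $k$ is as in Theorem~\ref{thm:main}.

\subsection{Varieties which are not simple}

Let $c(D,g)$ be the number of isogeny classes of $g$-dimensional abelian varieties over $k$ with endomorphism algebra isomorphic to $D$. By Poincar\'e reducibility, a product $\prod_i M_{r_i}(D_i)$ occurs in dimension $g$ exactly when we can write $g = \sum r_ig_i$ so that each pair $(D,g')$ appears at most $c(D,g')$ times among the $(D_i,g_i)$. The following proposition therefore extends Theorem~\ref{thm:main} to all abelian varieties.

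\begin{prop}
Suppose that $c(D,g) \ne 0$. If $n \ge 2$, then $c(D,g)$ is infinite. If $n = 1$, it is the number of Newton types of rank $1$ for $D$ with primitive slope function, where two are identified if they differ by an automorphism of $K$.
\end{prop}

\begin{proof}
If $n = 1$, a theorem of Grothendieck shows that the varieties in question are isogenous to varieties over $\Fbar$ \cite{OortCM}. By Honda--Tate theory \cite{TateHT} and Lemma~\ref{lem:Weil}, simple varieties over $\Fbar$ are classified up to isogeny by their centers together with their slope functions.

Let $n \ge 2$, and realize $(D,g)$ over an algebraic closure of $\FF_p(t)$. Substituting independent variables $t_1,\ldots,t_r$ for $t$ gives varieties $A_1,\ldots,A_r$. If $A_i$ were isogenous to $A_j$ with $i \ne j$, then specializing $t_j$ to a suitable element of $\Fbar$ would make $A_i$ isogenous to a variety over $\Fbar$. This would force $n = 1$. Hence $\End^0(\prod A_i) = D^r$. The specialization in Lemma~\ref{lem:specialize}, applied to this product, gives $r$ pairwise non-isogenous varieties over $k$ realizing $(D,g)$.
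\end{proof}

\subsection{Endomorphism ratios}

Write a positive rational number as $n/d$ with $n,d \ge 3$. Let $K$ be a quadratic imaginary field in which $p$ splits as $v\bar v$. Let $D$ have invariants $1/d$ and $-1/d$ at $v$ and $\bar v$, and be split elsewhere. Give $m_v$ the slope $1/d$ with multiplicity $n-2$, and the slope $1/d + 1/2$ with multiplicity $2$. Theorem~\ref{thm:main2} produces a simple abelian variety over $k$ of $p$-rank $0$ with $2g/[D:\QQ] = n/d$. This recovers the existence theorem of \cite{Tafazolian}.

\subsection{Comparison with characteristic zero}

In characteristic $0$ the degree $d$ divides $n$. By Theorem~\ref{thm:main}, a pair $(D,g)$ with $n \ge 3$ which occurs in characteristic $0$ therefore occurs in every characteristic.

The converse fails, and the set of characteristics in which a pair occurs can be governed by a splitting law. For example, let $K$ be a real quadratic field, and let $D$ be the quaternion algebra over $K$ ramified exactly at the two real places. Then $D \cong \QQ_{p,\infty} \otimes K$ if and only if $p$ does not split in $K$. So $D$ is the endomorphism algebra of an abelian sixfold in characteristic $p$ exactly when $p$ is inert or ramified in $K$. In characteristic $0$ there is no such sixfold, because $n = 3$ is odd.

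\end{document}
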